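\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\tr{\operatorname{tr}}
\newcommand\cl{\operatorname{cl}}

\begin{document}
\title{Quantum representations detect simple closed curves on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the AMU Conjecture for surface groups: an element which is not a power of a simple element has infinite order in the quantum representations of all sufficiently large levels. At prime levels we obtain polynomial thresholds, and for surfaces with boundary our threshold is optimal up to a constant. The proof combines a state sum for quantum traces with the positivity of the bracelets basis.
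\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$. An element of $\pi_1(S)$ is \emph{simple} if it is freely homotopic to an essential embedded loop. We write $i(\gamma)$ for the least number of double points of a generic loop freely homotopic to $\gamma$, and $\ell_X(\gamma)$ for word length in a finite generating set $X$. Given a level $p\geq5$ and an even color $c$, the TQFT of \cite{BHMV} provides a projective representation $\tilde\rho_{p,c}$ of the mapping class group $\Mod^1(S)$ of $S$ with a marked point. Odd levels give the $\mathrm{SO}(3)$ theory and even levels the $\mathrm{SU}(2)$ theory. Let $\rho_{p,c}$ be the restriction to the point--pushing subgroup $\pi_1(S)$. Our main result is that these representations characterize simple closed curves:

\begin{thm}\label{thm:main}
Fix an even integer $c\geq2$. There is a constant $C=C(S,X,c)$ such that the following hold for all $\gamma\in\pi_1(S)$.
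\begin{enumerate}
\item If $\gamma$ is a power of a simple element, then $\rho_{p,c}(\gamma)$ has order dividing $2p$.
\item If it is not, then $\rho_{p,c}(\gamma)$ has infinite order for every $p\geq C^{\,i(\gamma)}$.
\item In the latter case, $\rho_{p,c}(\gamma)$ also has infinite order for every prime $p\geq C\min\{i(\gamma),\ell_X(\gamma)\}^2$, with at most $g$ exceptions.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:poly}
There are explicit complex linear representations $\{\psi_n\}_{n\geq1}$ of $\pi_1(S)$, of dimension $O(n^{12g-12})$, under which simple elements have order $O(n^{2g+2})$, and with the following property. If $\ell_X(\gamma)\leq n$ or $i(\gamma)\leq n$, then $\psi_n(\gamma)$ has finite order if and only if $\gamma$ is a power of a simple element.
\end{cor}

Koberda and Santharoubane introduced the representations $\rho_{p,c}$ in \cite{KS1}. In \cite{KS2} they characterized simple elements using direct sums of representations induced from finite covers, with one summand for each non--simple element of length at most $n$. They also stated the \emph{AMU Conjecture for surface groups}, which predicts that the quantum representations themselves suffice. By a theorem of Kra \cite{Kra}, this is the conjecture of Andersen--Masbaum--Ueno \cite{AMU} for point--pushing maps. Part (2) of Theorem~\ref{thm:main} proves it, along with its $\mathrm{SU}(2)$ version from \cite{MS}. It was known for figure eight loops \cite{KS1,KS2}, and for Euler incompressible loops by March\'e--Santharoubane \cite{MS}. Other cases of the conjecture of \cite{AMU} in higher genus are due to Detcherry--Kalfagianni \cite{DK}, and to Detcherry \cite{De}, who treats the derived subgroup of the Johnson kernel at prime levels.

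For surfaces with boundary, where we count peripheral loops as simple, we can find the true order of magnitude of the threshold at prime levels.

\begin{thm}\label{thm:bdry}
Let $\Sigma$ be a compact connected oriented surface with $\partial\Sigma\neq\emptyset$ and $\chi(\Sigma)<0$, and give its basepoint an even color $c\geq2$. There is a constant $C$ as follows. Suppose $\gamma\in\pi_1(\Sigma)$ is not a power of a simple element, and that either $p\geq C^{\,i(\gamma)}$, or $p$ is a prime with $p\geq C\cdot i(\gamma)$. Then $\gamma$ has infinite order in the level $p$ representation for some coloring of $\partial\Sigma$. The bound $C\cdot i(\gamma)$ is optimal up to the value of $C$.
\end{thm}

For closed surfaces, we have not closed the gap between this linear lower bound and the quadratic upper bound of Theorem~\ref{thm:main}. Nor do we prove the conjecture of \cite{AMU} for all mapping classes, although in Section~\ref{sec:amu} we prove it at prime levels for those whose action on homology has spectral radius greater than one.

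We follow March\'e and Santharoubane \cite{MS} in approximating normalized quantum traces by a Laurent polynomial $P_\gamma(A)$, and in computing it with weighted multicurves. They estimate the degree of $P_\gamma$. We instead evaluate it at $A=-1$, where a positivity theorem of D.~Thurston \cite{Th} applies to every loop. The polynomial dependence of the traces on $p$ comes from work of Gilmer--Masbaum \cite{GM3} and Detcherry--Wolff \cite{DW}. We derive these expansions again because we need uniform bounds. Integral TQFT was applied to the AMU Conjecture, in a different way, in \cite{De}.

\section{Proof of the main result}

This section proves parts (1) and (2) of Theorem~\ref{thm:main}, assuming a lemma whose proof occupies Section~\ref{sec:links}. The letter $C$ denotes constants which depend only on $S$, $X$ and $c$, and which may change from line to line. The \emph{degree} of a Laurent polynomial $f$ is the largest absolute value of an exponent, and $\|f\|$ is the sum of the absolute values of the coefficients.

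\subsection{TQFT representations of surface groups}\label{ss:tqft}

We recall some facts from \cite{BHMV}. The theory at level $p$ depends on a primitive $2p$--th root of unity $A$, and we also use $A$ as a variable. Put $q=A^2$ and $\{j\}=q^j-q^{-j}$. The colors are $0,2,\ldots,p-3$ for odd $p$, and $0,1,\ldots,p/2-2$ for even $p$. Different choices of $A$ give Galois conjugate representations, so the order of $\rho_{p,c}(\gamma)$ does not depend on $A$.

The TQFT lifts each $\tilde\rho_{p,c}(f)$ to a linear map of a vector space $V_p(S,c)$, well defined up to a root of unity. A Dehn twist has a diagonalizable lift whose eigenvalues are $2p$--th roots of unity, and Dehn twists generate. Hence every lift has a root of unity as its determinant, and so \emph{$\tilde\rho_{p,c}(f)$ has finite order if and only if its lifts do}. The same holds for surfaces with colored boundary.

The Verlinde formula says that the space of a genus $h$ surface with points colored $c_1,\ldots,c_n$ has dimension
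\begin{equation}\label{eq:verlinde}
(-p)^{h-1}\sum_{1\leq j<p/2}\{j\}^{2-2h}\prod_{r=1}^n\frac{\{(c_r+1)j\}}{\{j\}}.
\end{equation}
Write $D_p=p^{g-1}\sum_j|\{j\}|^{2-2g}$ for the dimension of $V_p(S)$. Since $|\{j\}|=|1-q^{2j}|$, we get
\begin{equation}\label{eq:dim}
\begin{gathered}
\dim V_p(S,c)\leq(c+1)D_p,\qquad C^{-1}p^{3g-3}\leq D_p\leq Cp^{3g-3},\\
p^{g-1}\sum_{1\leq j<p/2}|\{j\}|^{3-2g}\leq CD_p\frac{\log p}{p}.
\end{gathered}
\end{equation}

Let $\gamma$ be an immersed loop, and give its graph $\{(\gamma(t),t)\}$ the band normal to $\gamma$ in $S$. Colored by $c$, this band in $S\times[0,1]$ defines a lift $U_\gamma$ of $\rho_{p,c}(\gamma)$. It closes up to a banded knot $\hat\gamma\subset S\times S^1$. Define polynomials by $e_m(z+z^{-1})=z^m+z^{m-2}+\cdots+z^{-m}$, and let $L_\gamma=e_c(\hat\gamma)$ be the corresponding combination of parallel copies of $\hat\gamma$. Then
\[
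\tr U_\gamma=Z_p(L_\gamma),
\]
where $Z_p$ is the invariant of links in $S\times S^1$, with $Z_p(\emptyset)=D_p$. This trace is unchanged by regular homotopy of $\gamma$.

\subsection{Trace functions and positivity}

For $\gamma\in\pi_1(S)$, let $t_\gamma$ be the function $\rho\mapsto\tr\rho(\gamma)$ on $\operatorname{Hom}(\pi_1(S),\mathrm{SL}_2(\C))$. Let $\mathcal O$ be the $\Q$--algebra generated by these functions. A \emph{bracelet} is a product
\[
\beta=t_{\alpha_1^{n_1}}\cdots t_{\alpha_s^{n_s}},
\]
where the $\alpha_r$ are disjoint, pairwise non--isotopic, essential simple closed curves and $n_r\geq1$. We write $|\beta|=s$, and allow $\beta=1$.

The algebra $\mathcal O$ is isomorphic to the skein algebra of $S$ at $A=-1$ \cite{Bul,CM}, and so to the one at $A=1$ \cite{Ba}. Under these isomorphisms a curve diagram goes to a product of trace functions, up to sign. Thus Theorems 1 and 2 of \cite{Th} give the following.

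\begin{thm}[D. Thurston]\label{thm:thurston}
The bracelets form a basis of $\mathcal O$. After changing the signs of some bracelets other than $1$, the structure constants are non--negative integers, and for each $\gamma$ one of $\pm t_\gamma$ has non--negative integer coordinates.
\end{thm}

Let $\tau\colon\mathcal O\to\Q$ be the coordinate of the bracelet $1$.

\begin{lem}\label{lem:pos}
Suppose $\gamma$ is not a power of a simple element, and put $\tau_n=\tau(t_{\gamma^{2n}})$. Then $4\leq\tau_1<\tau_2<\tau_3<\cdots$.
\end{lem}

\begin{proof}
Let $n_\beta\geq0$ be the coordinates of $\pm t_\gamma$ in the signed basis. We have $\beta^2=\prod_r(t_{\alpha_r^{2n_r}}+2)$, so $\tau(\beta^2)=2^{|\beta|}$. By positivity,
\[
\tau(t_\gamma^2)\geq N:=\sum_\beta n_\beta^2\,2^{|\beta|}.
\]
Evaluating $t_\gamma$ at the trivial representation gives $2=\sum_\beta\pm n_\beta2^{|\beta|}$. Hence the coordinate of $1$ is even, and so is $N$.

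Suppose $N\leq4$. Then either $t_\gamma=\pm2$, or the coordinate of $1$ vanishes. In the second case $\sum_{|\beta|=1}n_\beta$ is odd, which forces $t_\gamma=\pm t_{\alpha^n}$ with $\alpha$ simple. Now evaluate at lifts of Fuchsian representations. The first case is impossible because $\gamma\neq1$. In the second, $\gamma$ and $\alpha^n$ have the same length in every hyperbolic metric, so pinching $\alpha$ makes $\gamma$ arbitrarily short. But a sufficiently short closed geodesic is a power of a simple one \cite[Chapter 4]{Bus}. This contradiction shows $\tau(t_\gamma^2)\geq6$.

The same applies to $\gamma^n$ for $n\geq1$, since it has the same primitive root. So $t_{\gamma^{2n}}=t_{\gamma^n}^2-2$ has non--negative coordinates, and $\tau_n\geq4$. Finally,
\[
\tau_{n+1}+\tau_{n-1}=\tau(t_{\gamma^{2n}}t_{\gamma^2})\geq\tau_n\tau_1\geq4\tau_n.
\]
As $\tau_0=2<\tau_1$, the sequence increases by induction.
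\end{proof}

\subsection{Approximating quantum traces}

The next lemma is a uniform version of the main result of \cite{MS} for the links $L_\gamma$, together with the value of the limit at $A=-1$.

\begin{lem}\label{lem:approx}
Let $\gamma$ be a generic immersed loop with $k\geq1$ double points. There is $P_\gamma\in\Q[A^{\pm1}]$, of degree at most $Ck$ and with $\|P_\gamma\|\leq C^k$, such that:
\begin{enumerate}
\item $P_\gamma(-1)=\tau(1+t_{\gamma^2}+t_{\gamma^4}+\cdots+t_{\gamma^c})$;
\item If $A$ is a primitive $2p$--th root of unity and $\delta=\min_{1\leq a\leq c^2k+c}|\{a\}|$ is positive, then
\[
\left|\frac{\tr U_\gamma}{D_p}-P_\gamma(A)\right|\leq C^k\,\frac{\log p}{p\,\delta}.
\]
\end{enumerate}
\end{lem}

If $\gamma$ is not a power of a simple element, then Lemmas~\ref{lem:pos} and~\ref{lem:approx} give
\begin{equation}\label{eq:key}
2c+1\leq P_\gamma(-1)<P_{\gamma^3}(-1).
\end{equation}

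\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (1) and (2)]
Pushing the marked point along a simple loop is a product of two commuting Dehn twists of opposite signs. This gives (1).

For (2), represent $\gamma$ with $k=i(\gamma)\geq1$ double points. For large $p$ there is a primitive $2p$--th root of unity
\[
A=-e^{\sqrt{-1}\,\theta},\qquad p^{-1/2}\leq\theta\leq2p^{-1/2}.
\]
Indeed, we need an integer prime to $2p$ in an interval of length $\sqrt p/\pi$. Inclusion--exclusion counts such integers with main term $p^{1/2-o(1)}$ and error $p^{o(1)}$.

If $p\geq Ck^2$, then $|\{a\}|=2|\sin2a\theta|\geq p^{-1/2}$ for $1\leq a\leq c^2k+c$. Also $|P_\gamma(A)-P_\gamma(-1)|\leq C^kp^{-1/2}$. By Lemma~\ref{lem:approx},
\[
\left|\frac{\tr U_\gamma}{D_p}-P_\gamma(-1)\right|\leq C^k\frac{\log p}{\sqrt p}.
\]
The right side is at most $1$ once $p\geq C^k$, for a larger $C$. Then \eqref{eq:key} and \eqref{eq:dim} give
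\[
|\tr U_\gamma|\geq2cD_p>(c+1)D_p\geq\dim V_p(S,c).
\]
So $U_\gamma$ has an eigenvalue of modulus greater than $1$, and $\rho_{p,c}(\gamma)$ has infinite order.
\end{proof}

\section{Links in $S\times S^1$}\label{sec:links}

\subsection{Weighted multicurves}

Let $\mathcal K$ be the Kauffman bracket skein module of $S\times S^1$ over $\Q[A^{\pm1}]$. Let $\alpha\subset S$ be an oriented embedded circle, and let $(a,b)\in\Z^2$ have greatest common divisor $n\geq1$. We denote by $(a,b)_\alpha$ the result of applying $T_n$ to the curve of class $\frac an[\alpha]+\frac bn[S^1]$ on the torus $\alpha\times S^1$, where $T_n(z+z^{-1})=z^n+z^{-n}$. Set $(0,0)_\alpha=2$.

We use two formulas of Frohman--Gelca \cite{FG}; changing orientation conventions only changes the sign of the second coordinate. On parallel tori,
\begin{equation}\label{eq:fg}
(a,b)(a',b')=A^{a'b-ab'}(a+a',b+b')+A^{ab'-a'b}(a-a',b-b').
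\end{equation}
In a solid torus with meridian $(0,1)$, put $v_j=(-1)^{j-1}e_{j-1}(\text{core})$ for $j\geq1$, with $v_0=0$ and $v_{-j}=-v_j$. Then
\begin{equation}\label{eq:act}
(a,b)\,v_j=(-1)^{a+b}A^{ab}\left(q^{bj}v_{j+a}+q^{-bj}v_{j-a}\right).
\end{equation}

A \emph{weighted multicurve} is an element $x=\bigcup_{r=1}^s(a_r,b_r)_{\alpha_r}$ of $\mathcal K$, where $s\geq1$ and the $\alpha_r$ are disjoint, essential and pairwise non--isotopic. We call it \emph{vertical} if all $a_r$ vanish.

Let $\gamma$ be a generic loop with $k\geq1$ double points. Let $B\geq1$ be the least integer which bounds the number of essential circles in every complete smoothing of at most $c$ parallel copies of $\gamma$. Such a smoothing has at most $c^2k+c$ circles in all, so $B\leq c^2k+c$.

\begin{lem}\label{lem:expand}
We can write $L_\gamma=\sum_xf_x(A)\,x$, where each $f_x$ has degree at most $Ck$, where $\sum_x\|f_x\|\leq C^k$, and where each $x$ is a weighted multicurve with
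\[
\sum_r|a_r|\leq B,\qquad\sum_r|b_r|\leq c,\qquad\sum_rb_r\equiv0\pmod2.
\]
\end{lem}

\begin{proof}
It suffices to treat $m$ parallel copies of $\hat\gamma$, with $m\leq c$ even. This link meets one level $S\times\{*\}$ in $m$ points. Apply the Kauffman relation, away from that level, at the $m^2k$ crossings of its projection to $S$. Each of the $2^{m^2k}$ resulting links projects to disjoint circles. Its components are curves $(1,b)$ over these circles, with $\sum|b|\leq m$ and $\sum b$ even.

Next remove the inessential circles, innermost first. The skein module of a disk times $S^1$ is the polynomial ring on the fiber. By \eqref{eq:act} with the coordinates exchanged, surrounding a polynomial by $(1,b)$ raises its degree in the fiber by at most $|b|$, and changes its parity by $b$. This degree never exceeds $c$, so only finitely many linear maps occur. Hence each circle multiplies norms by at most $C$, and adds at most $C$ to the degree in $A$.

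What remains is at most $B$ essential circles, and some fibers. Regard each fiber as a curve $(0,1)$ parallel to an adjacent essential circle. If there is no such circle, use any essential curve, writing the empty link as $\frac12(0,0)$. Finally, multiply out each parallel family using \eqref{eq:fg}. This creates at most $2^{B+c}$ terms, with exponents of $A$ bounded by $Bc$, and it preserves the conditions on the weights.
\end{proof}

\subsection{A state sum}

The \emph{regions} of a weighted multicurve $x$ are the components $R$ of $S\setminus\bigcup\alpha_r$. They satisfy $\chi(R)\leq-1$ and $\sum_R\chi(R)=2-2g$. Let $R_r^\pm$ be the regions on the two sides of $\alpha_r$, which may coincide.

In the space of the torus at level $p$ we have $v_{j+p}=v_j$, and the $v_j$ with $1\leq j<p/2$ form an orthonormal basis. Thus $\langle v_j,v_{j'}\rangle=\delta_{j,j'}-\delta_{j,-j'}$, with indices taken modulo $p$. The following is a case of Turaev's shadow formula \cite{Tu}.

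\begin{lem}
Summing over all labelings of the regions by integers $1\leq j_R<p/2$, we have
\begin{equation}\label{eq:state}
Z_p(x)=(-p)^{g-1}\sum_{(j_R)}\ \prod_R\{j_R\}^{\chi(R)}\prod_r\big\langle(a_r,b_r)\,v_{j_{R_r^-}},\,v_{j_{R_r^+}}\big\rangle.
\end{equation}
\end{lem}

\begin{proof}
Let $\eta$ be the invariant of $S^3$, so that $\eta^2=-\{1\}^2/p$. The vector of $R\times S^1$ is
\[
\sum_j\big(\eta\{j\}/\{1\}\big)^{\chi(R)}\,v_j\otimes\cdots\otimes v_j.
\]
To check this, cap $\partial R$ with disks and place a colored fiber over each disk. These fillings span the dual space, and both vectors pair with them to give \eqref{eq:verlinde}. Gluing along the tori $\alpha_r\times S^1$ now gives \eqref{eq:state}, up to a framing factor independent of the weights. That factor is $1$, as one sees from $Z_p(\emptyset)=D_p$.
\end{proof}

For vertical $x$ all the labels must agree, and the term of the sum in \eqref{eq:state} with common label $j$ is
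\begin{equation}\label{eq:vert}
\{j\}^{2-2g}\prod_{r=1}^s(q^{b_rj}+q^{-b_rj}),
\end{equation}
provided that $\sum b_r$ is even. In that case the product is a Laurent polynomial in $w=q^{2j}$, with value $2^s$ at $w=1$.

\subsection{Proof of Lemma~\ref{lem:approx}}

Using Lemma~\ref{lem:expand}, define
\[
P_\gamma=\sum_{x\text{ vertical}}2^{s(x)}f_x,
\]
where $s(x)\leq3g-3$ is the number of curves of $x$. The bounds on its degree and norm are immediate.

There is a linear map $\cl\colon\mathcal K\to\mathcal O$ which sets $A=-1$ and sends a link to the product of the functions $-t_\lambda$, where $\lambda$ runs over the projections of its components to $S$. It is well defined by the trace identity in $\mathrm{SL}_2$ \cite{Bul}. As $c$ is even,
\[
\cl(L_\gamma)=e_c(-t_\gamma)=1+t_{\gamma^2}+\cdots+t_{\gamma^c}.
\]
If $x$ is vertical, then $\cl(x)=\prod_r2(-1)^{b_r}=2^{s(x)}$. Otherwise $\cl(x)=\pm\prod_rt_{\alpha_r^{a_r}}$ is a multiple of a bracelet other than $1$. Applying $\tau\circ\cl$ to Lemma~\ref{lem:expand} proves (1).

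For (2), suppose first that $x$ is vertical. The product in \eqref{eq:vert} differs from $2^{s(x)}$ by at most $C|1-w|=C|\{j\}|$. So \eqref{eq:dim} gives
\[
|Z_p(x)-2^{s(x)}D_p|\leq CD_p\frac{\log p}{p}.
\]

Now suppose that $a_r\neq0$ for some $r$. By \eqref{eq:act}, the pairings in \eqref{eq:state} are bounded, and in a nonzero term
\[
j_{R_r^+}\equiv\pm j_{R_r^-}\pm a_r\pmod p.
\]
Therefore $\delta\leq|\{a_r\}|\leq|\{j_{R_r^+}\}|+|\{j_{R_r^-}\}|$. The product over regions consists of $2g-2$ factors $\{j_R\}^{-1}$, with every region occurring, and so one factor has modulus at most $2/\delta$. The product of the others has modulus at most $\sum_R|\{j_R\}|^{3-2g}$. Since $S$ is connected, the label of any one region determines a nonzero term up to boundedly many choices. Using \eqref{eq:dim} again,
\[
|Z_p(x)|\leq\frac{C}{\delta}\,p^{g-1}\sum_j|\{j\}|^{3-2g}\leq CD_p\frac{\log p}{p\,\delta}.
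\]
Multiply these estimates by $|f_x(A)|$ and sum over $x$. As $\delta\leq2$, this proves (2).\qed

\section{An effective version of the main result}

From now on $p\geq5$ is prime. We show that finite order forces the traces to satisfy an exact identity, which for large $p$ contradicts \eqref{eq:key}. The loop $\gamma^3$ will be the threefold traversal of $\gamma$, made generic by a small regular homotopy, with $9k+2$ double points. Its trace is $\tr U_\gamma^3$.

\subsection{A Galois identity}

\begin{thm}[Gilmer--Masbaum \cite{GM1,GM2}]\label{thm:gm}
The space $V_p(S,c)$ contains a $\Z[q]$--lattice with the following property. Each $f\in\Mod^1(S)$ has a lift which preserves the lattice, and which acts on the composition factors of its reduction modulo $1-q$ through the image of $f$ in $\mathrm{Sp}(2g,\F_p)$.
\end{thm}

Let $\sigma$ be the automorphism $A\mapsto A^3$ of the cyclotomic field $\Q(q)$.

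\begin{lem}\label{lem:galois}
If $\rho_{p,c}(\gamma)$ has finite order, then $Z_p(L_{\gamma^3})=\sigma Z_p(L_\gamma)$. If moreover $\alpha$ is a simple closed curve disjoint from $\gamma$, then for every $a$,
\[
Z_p\big(L_{\gamma^3}\cup(3a,0)_\alpha\big)=\sigma Z_p\big(L_\gamma\cup(a,0)_\alpha\big).
\]
\end{lem}

\begin{proof}
The eigenvalues of $U_\gamma$ are roots of unity. Since point--pushing maps act trivially on homology, Theorem~\ref{thm:gm} shows that the ratio of any two is $1$ modulo a prime above $p$, and hence has $p$--power order. So all the eigenvalues have the same prime--to--$p$ part. The characteristic polynomial of $U_\gamma$ is defined over $\Q(q)$, so this common part lies in $\Q(q)$ and equals $\pm1$. Thus $\sigma$ extends to an automorphism which cubes every eigenvalue, proving the first claim.

The curve operator of $\alpha$ commutes with $U_\gamma$ and has eigenvalues of the form $-(q^m+q^{-m})$. Triangularizing both operators, we get
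\[
Z_p\big(L_\gamma\cup(a,0)_\alpha\big)=\sum_\nu\lambda_\nu(-1)^a(q^{am_\nu}+q^{-am_\nu}),
\]
where the $\lambda_\nu$ are the eigenvalues of $U_\gamma$. Apply the same automorphism.
\end{proof}

\subsection{Traces and rational functions}

For each $x$ in Lemma~\ref{lem:expand}, choose a region $R_0$. For $1\leq j<p/2$, let $z_x(j)$ be the sum of the terms in \eqref{eq:state} with $j_{R_0}=j$, without the factor $(-p)^{g-1}$. Each term is $p$--periodic in every label. It is also even in every label, since $\chi(R)$ has the parity of the number of boundary circles of $R$. So $z_x$ extends to an even function on the nonzero residues modulo $p$.

\begin{lem}\label{lem:terms}
There is a list of at most $C$ rational functions
\[
\phi(w)=\kappa A^mw^n\prod_R(1-q^{2h_R}w)^{\chi(R)},
\]
with $\kappa\in\Q$, $|m|\leq CB$, $|n|\leq C$, $|h_R|\leq B$ and $h_{R_0}=0$, such that for all primes $p>6B$ the number $z_x(j)$ is the sum of their contributions, defined as follows. A function of the \emph{first kind} contributes $\phi(q^{2j})$, or zero if $q^{2j}$ is a pole. A function of the \emph{second kind} does the same, but only when $2j\equiv m'\pmod p$, for a given integer $m'$ with $|m'|\leq3B$.

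The list does not depend on $p$. If $x$ is vertical, then all functions are of the first kind. If not, then each function of the first kind has some $h_R\neq0$.
\end{lem}

\begin{proof}
For vertical $x$, use \eqref{eq:vert}. In general, let the labels other than $j_{R_0}$ range over all nonzero residues, at the cost of a factor $\frac12$ for each. Expand each pairing into four terms by \eqref{eq:act}. Each choice of terms imposes one congruence $j_{R_r^+}\equiv\pm j_{R_r^-}\pm a_r$ for each $r$.

Solving these along a spanning tree of the dual graph gives $j_R\equiv\pm(j+h_R)$, with $|h_R|\leq B$ and $h_{R_0}=0$. Each remaining congruence reads $0\equiv m'$ or $2j\equiv m'$, with $|m'|\leq3B$. For $p>6B$, whether they are consistent is independent of $p$. If they are, then they leave $j$ free or impose one condition $2j\equiv m'$; these are the two kinds. If $j$ is free and all $h_R$ vanish, then the congruences force all $a_r$ to vanish.

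The summand is a rational multiple of $A^{m}q^{bj}\prod_R\{j+h_R\}^{\chi(R)}$, where $b=\sum\pm b_r$ is even. This has the stated form. Its poles correspond exactly to the excluded zero labels.
\end{proof}

Let $\Phi_\gamma(w,A)$ be the sum, over all $x$, of $f_x(A)$ times the functions of the first kind. Such a function has a pole of order $2g-2$ away from $0$ and $\infty$ only if all $h_R$ vanish. The pole is then at $w=1$, and $x$ is vertical. So \eqref{eq:vert} gives
\begin{equation}\label{eq:top}
\lim_{w\to1}(1-w)^{2g-2}\,\Phi_\gamma(w,A)=P_\gamma(A).
\end{equation}
This holds both when $A$ is a variable and when it is a primitive $2p$--th root of unity with $p>6B$.

\subsection{Surfaces with boundary}

\begin{proof}[Proof of Theorem~\ref{thm:bdry}]
Cap each boundary component of $\Sigma$ with a one--holed torus, to get a closed surface $S$. For a hyperbolic metric on $S$ with $\partial\Sigma$ geodesic, the geodesic of $\gamma$ lies in $\Sigma$. So $\gamma$ is not a power of a simple element of $\pi_1(S)$. By the factorization rules, $U_\gamma$ is a direct sum of copies of the operators given by the colorings of $\partial\Sigma$. It therefore suffices to show that $U_\gamma$ has infinite order. For $p\geq C^{\,i(\gamma)}$ this is Theorem~\ref{thm:main}(2).

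Represent $\gamma$ in $\Sigma$ with $k=i(\gamma)$ double points. Suppose that $U_\gamma$ has finite order at a prime $p\geq Ck$. Let $\alpha$ be a nonseparating curve in one of the caps. The expansion of Lemma~\ref{lem:expand} takes place in $\Sigma\times S^1$, and for each $x$ we let $R_0$ be the region containing $\alpha$. For $j\not\equiv0$, adding $(2j,0)_\alpha$ to $x$ inserts into \eqref{eq:state} the factor
\[
\langle v_{j_{R_0}+2j}+v_{j_{R_0}-2j},\,v_{j_{R_0}}\rangle=-\delta_{j_{R_0},j}-\delta_{j_{R_0},-j}.
\]
So by Lemma~\ref{lem:terms}, for all but $Ck$ residues $j$ we have
\[
Z_p\big(L_\gamma\cup(2j,0)_\alpha\big)=-(-p)^{g-1}\sum_xf_x(A)z_x(j)=-(-p)^{g-1}\Phi_\gamma(q^{2j},A).
\]
The same holds for $\gamma^3$. By Lemma~\ref{lem:galois},
\[
\Phi_{\gamma^3}(w,A)=\Phi_\gamma(w,A^3)
\]
for at least $p-Ck$ of the values $w=q^{6j}$. Both sides are rational functions of $w$ of degree at most $Ck$, so they coincide. Then \eqref{eq:top} shows that $P_{\gamma^3}(A)-P_\gamma(A^3)$ vanishes at our root of unity, which has degree $p-1$ over $\Q$. This Laurent polynomial has degree at most $Ck$, so it is zero. Setting $A=-1$ contradicts \eqref{eq:key}.

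For optimality, let $a$ and $b$ be cuffs of an essential pair of pants which generate its fundamental group. The only simple geodesics in a pair of pants are its cuffs, so $a^{2p}b$ is not a power of a simple element. Its length and its self--intersection number are $O(p)$. However, at level $p$ it has the same image as $b$, which has finite order.
\end{proof}

\subsection{Closed surfaces}

On a closed surface there may be no curve $\alpha$ with which to isolate one label, so we sum over $j$ instead.

\begin{lem}\label{lem:poly}
There is a function $F_\gamma(A,u)$ such that $Z_p(L_\gamma)=p^{g-1}F_\gamma(A,p)$ for all primes $p>CB$, and such that:
\begin{enumerate}
\item $F_\gamma$ is a combination of the $g+1$ monomials $1,u,u^2,u^4,\ldots,u^{2g-2}$, with coefficients rational in $A$;
\item Multiplication by $\Omega=\prod_{m=1}^{5B}(1-q^m)^{2g-2}$ turns each coefficient into an element of $\Q[A^{\pm1}]$ of degree at most $C(k+B^2)$;
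\item The coefficient of $u^{2g-2}$ is $\kappa_gP_\gamma(A)$, where $\kappa_g\neq0$ depends only on $g$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $Z_p(x)=\frac12(-p)^{g-1}\sum_{j\not\equiv0}z_x(j)$. A function of the second kind contributes $\phi(q^{m'})$ or $0$, independently of $p$, and $\Omega$ clears its denominator.

A function of the first kind contributes the sum of $\phi$ over those $p$--th roots of unity which are not poles. By the residue theorem, this is minus the sum of the residues of
\[
\phi(w)\,\frac{p}{w^p-1}\,\frac{dw}{w}
\]
at $0$, at $\infty$, and at the points $\xi=q^{-2h_R}$. As $p>|n|$, the residue at $\infty$ vanishes. The residue at $0$ is $-p$ times the constant coefficient of $\phi$, which is a Laurent polynomial in $A$ of degree at most $CB$. Substituting $w=\xi e^t$, the residue at $\xi$ is
\[
\sum_{r=0}^{2g-2}\frac{\mathsf B_r}{r!}\,p^r\,[t^{-r}]\,\phi(\xi e^t),
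\]
where the $\mathsf B_r$ are the Bernoulli numbers and $[t^{-r}]$ extracts a coefficient. Since $\mathsf B_r=0$ for odd $r>1$, we get (1).

If the pole at $\xi$ has order $\mu$, then these coefficients involve at most $\mu$ derivatives of the remaining $2g-2-\mu$ factors of $\phi$. So they are sums of fractions whose denominators have at most $2g-2$ factors $1-q^m$, with $0<|m|\leq4B$, and whose numerators have degree at most $CB$. With the bound on the degree of $f_x$, this gives (2).

Only poles of order $2g-2$ contribute to $p^{2g-2}$. So (3) follows from \eqref{eq:top} and $\mathsf B_{2g-2}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (3)]
Put $N=\min\{i(\gamma),\ell_X(\gamma)\}$. We can represent $\gamma$ so that $k+B^2\leq CN^2$ for both $\gamma$ and $\gamma^3$. If $N=i(\gamma)$, this follows from $B\leq c^2k+c$. If $N=\ell_X(\gamma)$, concatenate perturbed copies of fixed loops representing the generators. The result has at most $CN^2$ double points and length at most $CN$. Since essential circles have length bounded below, $B\leq CN$.

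Consider
\[
G(A,u)=F_{\gamma^3}(A,u)-F_\gamma(A^3,u).
\]
Its coefficient of $u^{2g-2}$ is nonzero at $A=-1$, by \eqref{eq:key}. Suppose that $\rho_{p,c}(\gamma)$ has finite order at a prime $p\geq CN^2$. By Lemma~\ref{lem:galois}, the function $G(\,\cdot\,,p)$ vanishes at a primitive $2p$--th root of unity. After clearing denominators, it is a Laurent polynomial over $\Q$ of degree less than $(p-1)/2$. Hence it vanishes identically.

Now specialize $A$ to a rational number at which $G$ is defined and nonzero. We obtain a nonzero real polynomial in $u$ with at most $g+1$ monomials, of which every such $p$ is a root. By Descartes' rule of signs, there are at most $g$ of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Take $c=2$, and let $p_0,\ldots,p_g$ be the first $g+1$ primes exceeding $Cn^2$. They are $O(n^2)$ by Bertrand's postulate. Let $\psi_n$ be the direct sum of the conjugation actions of $\rho_{p_r,2}$ on $\operatorname{End}V_{p_r}(S,2)$. Its dimension is $O(n^{12g-12})$ by \eqref{eq:dim}, and simple elements have order dividing $2p_0\cdots p_g$. The last assertion follows from parts (1) and (3) of Theorem~\ref{thm:main}.
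\end{proof}

\section{Remarks on the AMU Conjecture for mapping classes}\label{sec:amu}

The conjecture of \cite{AMU} predicts that if $f\in\Mod^1(S)$ has a pseudo-Anosov piece, then at every large level there is a color $c$ for which $\tilde\rho_{p,c}(f)$ has infinite order. Point--pushing maps act trivially on homology. A Galois argument like that of Lemma~\ref{lem:galois} handles the opposite situation, which in genus one was settled by Santharoubane \cite{Sa}.

\begin{thm}\label{thm:hom}
Suppose that the action of $f\in\Mod^1(S)$ on $H_1(S,\Z)$ has an eigenvalue off the unit circle. Then for every sufficiently large prime $p$, there is a color $c$ such that $\tilde\rho_{p,c}(f)$ has infinite order.
\end{thm}

Put $d=(p-1)/2$ and $y_a(t)=\sum_{b=0}^{d-1-a}t^{d-1-a-2b}$. We need the character formula of Gilmer and Masbaum \cite{GM2}. For $g\geq3$, the composition factors in Theorem~\ref{thm:gm} extend to rational representations of $\mathrm{Sp}(2g,\overline\F_p)$, and the sum of their formal characters is
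\[
\chi_c(t_1,\ldots,t_g)=\sum_{a_1,\ldots,a_g=0}^{d-1}N(2a_1,\ldots,2a_g,c)\prod_{r=1}^gy_{a_r}(t_r).
\]
Here $N(\cdots)$ is the dimension of the space of a sphere with the indicated colors.

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
We may assume $g\geq3$. Indeed, we can replace the marked point by a boundary circle, glue on a two--holed torus, and extend $f$ by the identity. The extension acts by direct sums of lifts of the $\tilde\rho_{p,c}(f)$.

Suppose that $\tilde\rho_{p,c}(f)$ has finite order for every $c$. Fix a prime above $p$ in the ring of algebraic integers. Let $\lambda_1^{\pm1},\ldots,\lambda_g^{\pm1}$ be the roots of unity of order prime to $p$ which reduce to the eigenvalues of $f$ on $H_1(S,\F_p)$. The lift of Theorem~\ref{thm:gm} has finite order. Its prime--to--$p$ part is a power of it, and has trace $\chi_c(\lambda_1,\ldots,\lambda_g)$. So this number lies in $\Q(q)$ for every $c$.

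Put $\omega_j=q^{2j}+q^{-2j}$. The sequences $y_a(t)$ and $\{(2a+1)j\}$ satisfy the recurrence $z_{a+1}+z_{a-1}=\omega z_a$, with $\omega=t+t^{-1}$ and $\omega=\omega_j$ respectively, and both vanish at $a=d$. Summation by parts gives
\[
(t+t^{-1}-\omega_j)\sum_{a=0}^{d-1}\{(2a+1)j\}\,y_a(t)=\{j\}\sum_{m=-d}^dt^m.
\]
Let $Q(z)=\prod_r(\lambda_r+\lambda_r^{-1}-z)$ and $\Psi=\prod_r\sum_{m=-d}^d\lambda_r^m$. Since the $\lambda_r$ have order prime to $p$, both $\Psi$ and the $Q(\omega_j)$ are nonzero. By \eqref{eq:verlinde},
\[
\chi_c(\lambda_1,\ldots,\lambda_g)=-\frac1p\sum_{j=1}^d\{j\}\{(c+1)j\}\,\frac{\Psi}{Q(\omega_j)}.
\]
The matrix $(\{(c+1)j\})_{c,j}$ is a multiple of the modular $S$--matrix, and so is invertible over $\Q(q)$. Hence $Q(\omega_j)/\Psi\in\Q(q)$ for all $j$. If $d>g$, then interpolation shows that $Q/\Psi$ has coefficients in $\Q(q)$, and so does $Q$, whose leading coefficient is $\pm1$. These coefficients are also algebraic integers in a cyclotomic field of conductor prime to $p$. So they lie in $\Z$.

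It follows that $\prod_r(z-\lambda_r)(z-\lambda_r^{-1})$ has integer coefficients, bounded by $4^g$. It is congruent modulo $p$ to the characteristic polynomial of $f$ on $H_1(S,\Z)$. For large $p$ the two polynomials are equal, contrary to the hypothesis on $f$.
\end{proof}

At prime levels, the conjecture for $\Mod^1(S)$ is thus reduced to mapping classes which act unipotently on homology. Theorem~\ref{thm:main} and \cite{De} settle it for two subgroups consisting of such classes. We do not know how to treat the general case.

\end{document}
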